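\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath,enumitem}

\title[Learning solution operators from boundedly many solutions]{A generalized finite element method that learns a solution operator from boundedly many solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumptions}{Assumptions}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\card}{card}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\per}{\mathrm{per}}

\begin{document}

\begin{abstract}
We ask how many solutions of an elliptic system with unknown, bounded and measurable coefficients must be observed in order to approximate its solution operator to accuracy $\epsilon$. Earlier bounds grow polylogarithmically in $1/\epsilon$. We prove that a number independent of $\epsilon$ suffices. The right-hand sides are samples of one fixed Gaussian field, the solutions are observed through perturbed cell averages, and no adjoint problem is solved. The analysis uses the exponential decay behind the local orthogonal decomposition technique. We also obtain a bounded sample size for parabolic systems whose coefficients are rough in both space and time.
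\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
The coefficients that describe a composite or a porous medium are often unknown, while its response to a given load can be measured. One then wants to predict the response to all other loads, that is, to learn the solution operator $G\colon f\mapsto u$ from pairs $(f_m,Gf_m)$. Each pair costs an experiment or a fine scale simulation. A basic question in operator learning is therefore how many pairs are needed to approximate $G$ to accuracy $\epsilon$.

For elliptic equations with bounded measurable coefficients in three dimensions, Boull\'e and Townsend \cite{BT} proved a bound that is polynomial in $1/\epsilon$. Boull\'e, Halikias, and Townsend \cite{BHT} reduced it to a polylogarithmic one. The best bound known to us is that of Sch\"afer and Owhadi \cite{SO}, who recover a symmetric operator in $d$ dimensions from $O(\log^{d+1}(1/\epsilon))$ solutions. For nonsymmetric problems without access to the adjoint, algebraic rates are proved in \cite{BHOT}. For parabolic equations a polynomial bound is given in \cite{BKST}.

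The polylogarithmic bounds come from recovering a sparse or hierarchical matrix, see also \cite{LLY}, whose bandwidth or ranks grow with the accuracy. The ranks are governed by the approximability of local solutions, studied in \cite{BH,BL,Ma}. Hauck, Ma, and Peterseim \cite{HMP} recently proved the conjectured rate $\exp(-cn^{1/(d-1)})$ for approximation in $n$ dimensions. It leads to ranks of order $\log^{d-1}(1/\epsilon)$, which are still unbounded. On the other hand, finitely many suitable solutions determine a sufficiently regular coefficient \cite{BU}, and under a Cordes type condition $d$ global solutions suffice to build a multiscale method for a known coefficient \cite{OZ}. These arguments do not cover general rough coefficients.

In this paper we prove that the number of pairs need not grow at all. There is a number $q$, depending only on the dimension, the number of components, and the ellipticity ratio, such that $q$ random pairs determine $G$ to every accuracy (Theorem~\ref{thm:main}). Higher accuracy is obtained by reading the same $q$ solutions more closely, with a resolution and a precision that are polynomial in $\epsilon$. No symmetry, smoothness, or scale separation is assumed. It follows that $q$ random solutions almost surely identify a rough anisotropic coefficient, with H\"older stability for $G$ (Corollary~\ref{cor:stab}). The sample size is also bounded for parabolic systems (Theorem~\ref{thm:par}).

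The main tool is the idea behind the local orthogonal decomposition of M{\aa}lqvist and Peterseim \cite{MP14}, which M{\aa}lqvist and Persson \cite{MP17} adapted to thermoelasticity. A local solution in the kernel of a coarse interpolation decays exponentially over layers of elements, at a rate that does not depend on the variations of the coefficients. We use this twice. Applied on all dyadic scales, it shows that on a patch of size $H$ the solutions have a \emph{bounded} number of degrees of freedom, up to a high power of $H$. Hence a new solution is, on each patch, close to a linear combination of the observed ones. Applied on the measurement scale, it shows that these combinations can be found by matching cell averages on overlapping patches, a step in which the coefficients do not appear.

Several ingredients are borrowed. Our proof of the decay follows the iterated Caccioppoli argument of \cite{BH,Ma}. Passing from one scale to many by multiplying volumes is the mechanism behind the dimension bounds for harmonic functions of polynomial growth \cite{CM,Li}. Gaussian sampling of a low-dimensional range is taken from \cite{HMT}. It is used with known coefficients and local solves in \cite{BS,CLLW}. The gluing is the partition of unity method \cite{BM}. Quasi-local models were fitted to coarse measurements in \cite{CMP}.

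Our guarantee holds with high probability for each fixed coefficient, whereas that of \cite{SO} is deterministic. The method does, however, come with a computable error bound. We have not optimized the value of $q$, which is large.

Section~\ref{sec:problem} states the problem and Section~\ref{sec:num} defines the data and the method. The local estimates are proved in Section~\ref{sec:loc} and the error bounds in Section~\ref{sec:error}. Section~\ref{sec:ex} contains three examples.

\section{Problem formulation}\label{sec:problem}
Let $\Omega$ be a nonempty open subset of the unit cube $(0,1)^d$. We consider functions with values in $\R^\nu$ and set $V:=(H^1_0(\Omega))^\nu$. Elements of $V$ are extended by zero. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L_2$ on the unit cube, and $\|\cdot\|_\omega$ for the norm of $L_2(\omega)$. With $Dv:=(v,\nabla v)$ we have $\|v\|_{H^1}=\|Dv\|$. The unknown bilinear form is
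\[
a(v,w):=\int_\Omega A\,Dv\cdot Dw\,\mathrm{d}x,\qquad v,w\in V.
\]

\begin{assumptions}
There are known constants $0<\alpha\le\beta$ such that
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $A$ is a measurable matrix field with $|A|\le\beta$ almost everywhere in the operator norm,
\item\label{A2} $a(v,v)\ge\alpha\|v\|_{H^1}^2$ for all $v\in V$.
\end{enumerate}
\end{assumptions}

We set $\Lambda:=\beta/\alpha$. The stationary solution operator $G$ maps $f\in L_2(\Omega)$ to the function $Gf\in V$ with
\begin{equation}\label{weak}
a(Gf,v)=(f,v),\qquad\forall v\in V.
\end{equation}
It satisfies $\|Gf\|_{H^1}\le\alpha^{-1}\|f\|$. If $f$ is defined on a larger set, $G$ acts on its restriction to $\Omega$.

In the time-dependent problem, $A$ is measurable on $(0,1)\times\Omega$ and satisfies \ref{A1}--\ref{A2} for almost every $t$. Then $Gf$ is the function $u\in L_2(0,1;V)\cap H^1(0,1;V')$ with $u(0)=0$ and
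\begin{equation}\label{weakpar}
\langle\dot u,v\rangle+a(t;u,v)=(f,v),\qquad\forall v\in V,\ \text{a.e. }t\in(0,1).
\end{equation}
We extend $u$ by zero to $t<0$, and all norms then include integration in time. Testing with $u$ gives $\|u\|_{L_2(V)}\le\alpha^{-1}\|f\|_{L_2(V')}$.

All cubes are open and parallel to the axes. For a cube $Q$ we let $Q^\delta$ be the concentric cube whose side is longer by $2\delta$. For the time-dependent problem only, we add a condition that holds in every Lipschitz domain.
\begin{enumerate}[label=(A\arabic*)]
\setcounter{enumi}{2}
\item\label{A3} There is $c_\Omega>0$ such that $|Q^h\setminus\Omega|\ge c_\Omega h^d$ for every cube $Q\not\subset\Omega$ of side $h\le1$.
\end{enumerate}

The task is to choose $f_1,\dots,f_q$, observe $u_m:=Gf_m$, and approximate $G$ in the operator norm of $L_2$. Constants $C$ may depend on $d$, $\nu$, $\alpha$, $\beta$, on the integers $s$ and $q$ below, and, in the time-dependent case, on $c_\Omega$. They depend neither on the mesh sizes nor on any other property of $A$.

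\section{Numerical approximation}\label{sec:num}
We describe the data and the method for the stationary problem, and then list the changes needed for \eqref{weakpar}.

\subsection{Data}
Let $\{e_l\}$ be the real trigonometric orthonormal basis of $L_2((0,1)^d)^\nu$, extended periodically, with $(1-\Delta)e_l=\mu_l^2e_l$ and $\mu_l\ge1$. The periodic Sobolev space $H^\sigma_\per$ has the norm $\|f\|_\sigma^2:=\sum_l\mu_l^{2\sigma}(f,e_l)^2$. Fix an integer $s\ge d+4$ and let
\begin{equation}\label{param}
M:=\lceil2\Lambda\rceil,\qquad q\ge7\nu(8s^2M)^d,\qquad\theta:=\frac{s-d-3}{s+d+1}.
\end{equation}
With independent standard normal variables $\xi_{m,l}$, the right-hand sides are
\begin{equation}\label{inputs}
f_m:=\sum_l\mu_l^{-(s+d)}\xi_{m,l}\,e_l,\qquad m=1,\dots,q.
\end{equation}
They are drawn once and do not depend on the desired accuracy. Since $\sum_l\mu_l^{-2d}<\infty$, they belong to $H^s_\per$ almost surely, and
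\[
S:=1+\Big(\sum_{m=1}^q\|f_m\|_s^2\Big)^{1/2}\quad\text{satisfies}\quad\E S^2\le C.
\]

The accuracy is controlled by an integer $j\ge3$, through
\begin{equation}\label{mesh}
H:=2^{-j},\qquad k:=sj,\qquad h:=H/(kM).
\end{equation}
Let $\mathcal T_H$ and $\mathcal T_h$ be the Cartesian meshes of $\R^d$ with these widths and a vertex at the origin. We denote by $\Pi_h$ the operator that takes averages over the cells of $\mathcal T_h$, and by $P_h$ the space of piecewise constant functions on $\mathcal T_h$ that vanish outside the unit cube. The measurements are any functions $y_1,\dots,y_q\in P_h$ with
\begin{equation}\label{noise}
\Big(\sum_{m=1}^q\|y_m-\Pi_hu_m\|^2\Big)^{1/2}\le H^{s-1}.
\end{equation}
The measurement errors may depend on $A$ and on the $f_m$ in an arbitrary way.

\subsection{Generalized finite element}
Let $\mathcal N$ be the set of vertices of $\mathcal T_H$ in $[0,1]^d$. Each $z\in\mathcal N$ has a multilinear hat function $\varphi_z$ and a patch $\omega_z:=z+(-3H,3H)^d$. Given vectors $c=(c_z)_{z\in\mathcal N}$ with $c_z\in\R^q$, we write
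\[
F_z:=\sum_{m}c_{z,m}f_m,\qquad U_z:=\sum_{m}c_{z,m}u_m,\qquad Y_z:=\sum_{m}c_{z,m}y_m.
\]
Thus $U_z=GF_z$. The associated generalized finite element function is
\[
u_c:=\sum_{z\in\mathcal N}\varphi_zU_z\in V.
\]

\subsubsection{Stationary problem}
For a periodic right-hand side $f$ we look for $c$ such that $F_z$ matches $f$ on $\omega_z$, while all the $Y_z$ match a common function $w\in P_h$. To this end we define $J_f(c,w):=\sum_{z\in\mathcal N}r_z^2$, where
\begin{equation}\label{functional}
r_z^2:=\|F_z-f\|_{\omega_z}^2+H^{-4}\|Y_z-w\|_{\omega_z}^2+S^2H^{2s-6}|c_z|^2 .
\end{equation}
The quadratic form $J_0$ vanishes only for $c=0$ and $w=0$. Hence $J_f$ has a unique minimizer, which depends linearly on $f$.

A general $f\in L_2(\Omega)$ is first extended by zero to the unit cube and truncated to
\[
Pf:=\sum_{\mu_l\le H^{-\theta}}(f,e_l)e_l .
\]
The method is to compute the minimizer $(c,w)$ of $J_{Pf}$ and to set
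\begin{equation}\label{method}
\widehat G_Hf:=w,\qquad G_Hf:=u_c .
\end{equation}
This is a sparse linear least squares problem with $O(h^{-d})$ unknowns. The operator $\widehat G_H$ uses only the pairs $(f_m,y_m)$. The operator $G_H$ is available if the $u_m$ are also known on the fine scale. Neither uses $A$.

\subsubsection{Time-dependent problem}\label{sec:parmethod}
Here the unit cube is $(0,1)^{d+1}$ and the $e_l$ are periodic in all $d+1$ variables. The cells of $\mathcal T_H$ and $\mathcal T_h$ have the same spatial widths as before, and lengths $H^2$ and $h^2$ in time. The patch of a node $z=(t_z,x_z)$ is
\[
\omega_z:=(t_1-36H^2,t_1)\times\big(x_z+(-3H,3H)^d\big),\qquad t_1:=\min(t_z+H^2,1).
\]
We replace $d$ by $d':=d+2$ in \eqref{param}, \eqref{inputs}, and the condition on $s$, and we take for $M$ the integer from Lemma~\ref{lem:pardecay}. The remaining definitions are unchanged.

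\section{Localization}\label{sec:loc}
This section contains the deterministic local estimates. For a Lipschitz function $\chi$ we have $D(\chi v)=\chi Dv+N_\chi v$, where $N_\chi v:=(0,v\otimes\nabla\chi)$. Consequently
\begin{equation}\label{product}
a(\chi v,w)=a(v,\chi w)+(AN_\chi v,Dw)-(ADv,N_\chi w),\qquad v,w\in V.
\end{equation}

\subsection{Stationary problem}
We call $v\in V$ a \emph{local solution} in a cube $\omega$, with right-hand side $g$, if $a(v,w)=(g,w)$ for all $w\in V$ that vanish outside $\omega$. The cube need not lie in $\Omega$. We begin with the Caccioppoli inequality.

\begin{lemma}\label{lem:cacc}
If $v$ is a local solution in $\omega^\delta$ with right-hand side $g$, then
\[
\|Dv\|_\omega\le\frac{3\Lambda}{\delta}\|v\|_{\omega^\delta}+\frac{\delta}{2\beta}\|g\|_{\omega^\delta}.
\]
\end{lemma}
\begin{proof}
Let $\chi:=(1-\dist(\cdot,\omega)/\delta)_+$, with the distance taken in the maximum norm, so that $|\nabla\chi|\le1/\delta$. Put $X:=\|D(\chi v)\|$ and $Y:=\|v\|_{\omega^\delta}/\delta$. Then $\|N_\chi v\|\le Y$ and $\|\chi Dv\|\le X+Y$. Choosing $w=\chi v$ in \eqref{product} gives
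\begin{equation}\label{caccproof}
\alpha X^2\le\delta Y\|g\|_{\omega^\delta}+\beta XY+\beta(X+Y)Y .
\end{equation}
Hence $(X-\Lambda Y)^2\le2\Lambda^2Y^2+\alpha^{-1}\delta Y\|g\|_{\omega^\delta}$, and by Young's inequality
\[
X\le(1+\sqrt2+\tfrac12)\Lambda Y+\frac{\delta}{2\beta}\|g\|_{\omega^\delta}.\qedhere
\]
\end{proof}

In the next lemma $\Pi_h$ refers to any Cartesian mesh of width $h$, and $k\ge1$ is any integer. For $g=0$ and $v$ in the fine scale space $\{v\in V:\Pi_hv=0\}$, it expresses the exponential decay used in \cite{MP14,MP17}.

\begin{lemma}\label{lem:decay}
Let the cube $\omega$ be a union of cells and let $\omega':=\omega^{kMh}$. If $v$ is a local solution in $\omega'$ with right-hand side $g$, then
\begin{equation}\label{decay}
\|v\|_\omega\le2\|\Pi_hv\|_{\omega'}+Ch^2\|g\|_{\omega'}+2^{-k}\|v\|_{\omega'} .
\end{equation}
\end{lemma}
\begin{proof}
Let $\omega_i:=\omega^{iMh}$. Poincar\'e's inequality on each cell and Lemma~\ref{lem:cacc} with $\delta=Mh$ give, for $0\le i<k$,
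\begin{align*}
\|v\|_{\omega_i}&\le\|\Pi_hv\|_{\omega'}+\frac h\pi\|\nabla v\|_{\omega_i}\\
&\le\|\Pi_hv\|_{\omega'}+\frac{Mh^2}{2\pi\beta}\|g\|_{\omega'}+\frac{3\Lambda}{\pi M}\|v\|_{\omega_{i+1}} .
\end{align*}
The last factor is at most $1/2$ because $M\ge2\Lambda$. Iterating proves \eqref{decay}.
\end{proof}

We now pass through many scales. Imposing new constraints on each scale would make their number grow with the number of scales. This is avoided by Horn's inequality \cite{Horn}: the singular values $\sigma_1\ge\sigma_2\ge\dots$ of compact operators between Hilbert spaces satisfy
\begin{equation}\label{horn}
\prod_{i=1}^n\sigma_i(T_1T_2)\le\prod_{i=1}^n\sigma_i(T_1)\,\sigma_i(T_2),\qquad n\ge1.
\end{equation}

\begin{lemma}\label{lem:scales}
Let $Q_0,\dots,Q_L$ be concentric cubes, where $Q_l$ has side $2^lr$. Let $X_l$ be the closure in $L_2(Q_l)$ of the local solutions in $Q_l$ with right-hand side zero. Let $\ell\ge1$ be an integer and $N:=\nu(4\ell M)^d$. Then $X_L$ has a closed subspace of codimension at most $2N$ on which
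\[
\|v\|_{Q_0}\le2^{-\ell L/2}\|v\|_{Q_L}.
\]
\end{lemma}
\begin{proof}
We may assume $L\ge1$. The restriction $T_l\colon X_l\to X_{l-1}$ has norm at most one. Divide $Q_l$ into $(4\ell M)^d$ equal cells, of width $h$ say. Then $Q_{l-1}$ is a union of cells and $Q_l=Q_{l-1}^{\ell Mh}$. By Lemma~\ref{lem:decay} and density,
\[
\|T_lv\|_{Q_{l-1}}\le2\|\Pi_hv\|_{Q_l}+2^{-\ell}\|v\|_{Q_l},\qquad\forall v\in X_l .
\]
The kernel of $\Pi_h$ has codimension at most $N$ in $X_l$. As $\ell$ is arbitrary, $T_l$ is compact, and $\sigma_{N+1}(T_l)\le2^{-\ell}$. For $T:=T_1\cdots T_L$ we obtain from \eqref{horn}
\[
\sigma_{2N}(T)^{2N}\le\prod_{l=1}^L\prod_{i=1}^{2N}\sigma_i(T_l)\le2^{-\ell NL}.
\]
The orthogonal complement of the first $2N$ right singular vectors of $T$ is therefore a subspace of the required kind.
\end{proof}

The following lemma provides, for each patch, a fine scale space of right-hand sides. Its codimension does not depend on the size of the patch.

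\begin{lemma}\label{lem:local}
Let $n:=3\nu(8s^2M)^d$. For every cube $\omega$ of side $r\le1$ there is a closed subspace $W_\omega\subset H^s_\per$ of codimension at most $n$ such that
\begin{equation}\label{local}
\|f\|_\omega+\|Gf\|_\omega\le Cr^{s-1}\|f\|_s,\qquad\forall f\in W_\omega .
\end{equation}
\end{lemma}
\begin{proof}
Let $L:=\lfloor s^{-1}\log_2(1/r)\rfloor$ and take $Q_0=\omega$ and $Q:=Q_L$ in Lemma~\ref{lem:scales}. The side $R=2^Lr$ of $Q$ satisfies $R\le r^{1-1/s}\le1$, and $2^{-L}\le2r^{1/s}$. With $1_Q$ the indicator function of $Q$, we split
\[
Gf=G(1_Qf)+v,\qquad v:=G\big((1-1_Q)f\big).
\]
The map $f\mapsto v|_Q$ is linear and bounded from $H^s_\per$ to $X_L$. We define $W_\omega$ by two conditions. First, $f$ is orthogonal in $L_2(Q)$ to all polynomials of degree less than $s$. Second, $v|_Q$ lies in the subspace of Lemma~\ref{lem:scales} with $\ell=2s^2$. The codimension is at most $\nu s^d+2\nu(8s^2M)^d\le n$.

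The first condition and the Bramble--Hilbert lemma give
\[
\|f\|_Q\le CR^s\|f\|_s\le Cr^{s-1}\|f\|_s .
\]
This also bounds $\|G(1_Qf)\|\le\alpha^{-1}\|f\|_Q$. The second condition gives
\[
\|v\|_\omega\le2^{-s^2L}\|v\|_Q\le2^{s^2}r^s\alpha^{-1}\|f\|_s .
\]
Adding these estimates proves \eqref{local}.
\end{proof}

\subsection{Time-dependent problem}
Cubes are now replaced by boxes $\omega=(t_0,t_1)\times Q$ with $t_1\le1$. These are enlarged backward in time only, $\omega^\delta:=(t_0-\delta^2,t_1)\times Q^\delta$. A local solution in $\omega$ is a function $v\in L_2(0,1;V)\cap H^1(0,1;V')$ with $v(0)=0$ that satisfies \eqref{weakpar}, with right-hand side $g$, for almost every positive $t\in(t_0,t_1)$ and all test functions that vanish outside $Q$. The equation continues to hold for $t<0$ if we set $g=0$ there, which can only decrease the norms of $g$ below. Cells have spatial width $h\le1$ and length $h^2$ in time.

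\begin{lemma}\label{lem:pardecay}
Assume \ref{A1}--\ref{A3}. A local solution in $\omega^\delta$ satisfies
\begin{equation}\label{parcacc}
\|Dv\|_\omega\le C\delta^{-1}\|v\|_{\omega^\delta}+C\delta\|g\|_{\omega^\delta}.
\end{equation}
If $\omega$ is a union of cells, a local solution in $\omega$ satisfies
\begin{equation}\label{parpoinc}
\|v-\Pi_hv\|_\omega\le Ch\|Dv\|_{\omega^h}+Ch^2\|g\|_\omega .
\end{equation}
Moreover, Lemma~\ref{lem:decay} holds for boxes, with an integer $M=M(d,\nu,\alpha,\beta,c_\Omega)$.
\end{lemma}
\begin{proof}
Multiply the cutoff in the proof of Lemma~\ref{lem:cacc} by the piecewise affine function of time that rises from $0$ at $t_0-\delta^2$ to $1$ at $t_0$. Call the product $\chi$, and integrate over $(t_0-\delta^2,t_1)$. Then
\[
\int\langle\dot v,\chi^2v\rangle\,\mathrm{d}t\ge-\iint\chi\dot\chi|v|^2\,\mathrm{d}x\,\mathrm{d}t\ge-Y^2 .
\]
Hence \eqref{caccproof} holds with $Y^2$ added on the right, which gives \eqref{parcacc}.

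Next consider a cell $K=I\times Q$. If $Q\not\subset\Omega$, then \ref{A3} and Poincar\'e's inequality give
\[
\|v-\Pi_hv\|_K\le\|v\|_K\le Ch\|\nabla v\|_{I\times Q^h}.
\]
If $Q\subset\Omega$, choose $\psi\in C_0^\infty(Q)$ with integral one and $|\psi|+h|\nabla\psi|\le Ch^{-d}$, and let $b(t):=\int v\psi\,\mathrm{d}x$. Then $\|v-b\|_K\le Ch\|\nabla v\|_K$. Testing each component of the equation with $\psi$ gives
\[
|\dot b(t)|\le Ch^{-d/2}\big(h^{-1}\|Dv(t)\|_Q+\|g(t)\|_Q\big).
\]
Since $|I|=h^2$, the function $b$ differs from its mean over $I$ by at most $Ch\|Dv\|_K+Ch^2\|g\|_K$ in $L_2(K)$. Summing over the cells proves \eqref{parpoinc}.

Finally, we combine \eqref{parpoinc} with \eqref{parcacc} on $\omega^h$, taking $\delta=(M-1)h$. This yields
\[
\|v\|_\omega\le\|\Pi_hv\|_\omega+CMh^2\|g\|_{\omega^{Mh}}+\frac{C}{M-1}\|v\|_{\omega^{Mh}},
\]
with $C$ independent of $M$. Fix $M$ so that the last factor is at most $1/2$. The boxes obtained by $k$ successive enlargements by $Mh$ lie in $\omega^{kMh}$, so iteration gives \eqref{decay}.
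\end{proof}

\begin{lemma}\label{lem:parlocal}
Assume \ref{A1}--\ref{A3}. Lemma~\ref{lem:local} holds with $n=3\nu(8s^2M)^{d'}$ for boxes of spatial side $r\le1$ and length $r^2$ in time.
\end{lemma}
\begin{proof}
Let $Q_l$ have the same final time and spatial center as $\omega$, spatial side $2^lr$, and length $4^lr^2$. With $\delta:=2^{l-2}r$ and $h:=\delta/(\ell M)$, the box $Q_{l-1}$ is a union of cells and $Q_{l-1}^\delta\subset Q_l$. The box $Q_{l-1}^\delta$ consists of
\[
5(\ell M)^2(4\ell M)^d\le(4\ell M)^{d'}
\]
cells. The proof of Lemma~\ref{lem:scales} thus applies with $N=\nu(4\ell M)^{d'}$.

In the proof of Lemma~\ref{lem:local}, all edges of $Q_L$ have length at most $R$. Scaling each variable separately shows that the Bramble--Hilbert estimate still holds, now with at most $\nu s^{d+1}$ conditions. The rest of that proof uses only the boundedness of $G$ in $L_2$.
\end{proof}

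\section{Error analysis}\label{sec:error}
\subsection{Stationary problem}
We can now state the main result.

\begin{theorem}\label{thm:main}
Assume \ref{A1}--\ref{A2}, and let $s\ge d+4$, $q$, and $\theta$ be as in \eqref{param}. There is a random variable $\Xi\ge1$, determined by $A$ and $f_1,\dots,f_q$, with $\E\Xi\le C$, such that the following holds almost surely. For every $H=2^{-j}$ with $j\ge3$, all measurements that satisfy \eqref{noise}, and all $f\in L_2(\Omega)$,
\[
\|Gf-\widehat G_Hf\|+\|Gf-G_Hf\|_{H^1}\le C\,\Xi\,H^\theta\|f\| .
\]
\end{theorem}

By Markov's inequality, the error in operator norm is at most $\epsilon$ with probability at least $1-p$, as soon as $H\le(p\epsilon/C)^{1/\theta}$. The number $q$ of solutions depends neither on $\epsilon$ nor on $p$.

We split the argument into a reliability estimate and an approximation estimate. The first is deterministic and holds for arbitrary $(c,w)$.

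\begin{lemma}\label{lem:reliable}
Assume \ref{A1}--\ref{A2} and \eqref{noise}. For all $f\in H^0_\per$, all $c$, and all $w\in P_h$,
\[
\|Gf-u_c\|_{H^1}+\|\Pi_hGf-w\|\le C\,J_f(c,w)^{1/2}.
\]
\end{lemma}
\begin{proof}
By \eqref{noise} and \eqref{functional},
\begin{equation}\label{small}
\|Y_z-\Pi_hU_z\|\le H^{s-1}|c_z|\le H^2r_z,\qquad H^s\|U_z\|\le CH^sS|c_z|\le CH^2r_z .
\end{equation}
For each cell $K\in\mathcal T_H$ in the unit cube, fix a vertex $z_K$. For any vertex $z$ of $K$, the function
\[
e_{z,K}:=U_z-U_{z_K}
\]
is a solution with right-hand side $g=F_z-F_{z_K}$. Since $K^{2H}\subset\omega_z\cap\omega_{z_K}$, we may compare both $F_z$ and $F_{z_K}$ with $f$, and both $Y_z$ and $Y_{z_K}$ with $w$. Together with \eqref{small} this gives
\[
\|g\|_{K^{2H}}\le r_z+r_{z_K},\qquad\|\Pi_he_{z,K}\|_{K^{2H}}\le2H^2(r_z+r_{z_K}).
\]
By \eqref{mesh} we have $kMh=H$ and $2^{-k}=H^s$. We apply Lemma~\ref{lem:decay} with $\omega=K^H$ and use \eqref{small} for its last term. Then we apply Lemma~\ref{lem:cacc} with $\omega=K$ and $\delta=H$. The result is
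\begin{equation}\label{mismatch}
\|e_{z,K}\|_{K^H}\le CH^2(r_z+r_{z_K}),\qquad\|De_{z,K}\|_K\le CH(r_z+r_{z_K}).
\end{equation}

Let $v\in V$. We use \eqref{product} with $\chi=\varphi_z$ and sum over $z$. On each $K$ we have $\sum_z\varphi_z=1$ and $\sum_z\nabla\varphi_z=0$, so $U_z$ may be replaced by $e_{z,K}$ in the terms that contain $\nabla\varphi_z$. This gives
\begin{align}\label{residual}
a(u_c,v)-(f,v)&=\sum_{z}(F_z-f,\varphi_zv)\\
&\quad+\sum_K\sum_{z\in\overline K}\int_{K\cap\Omega}\big(AN_{\varphi_z}e_{z,K}\cdot Dv-ADe_{z,K}\cdot N_{\varphi_z}v\big)\,\mathrm{d}x .\notag
\end{align}
We have $|\nabla\varphi_z|\le C/H$, each cell has $2^d$ vertices, and each node belongs to at most $2^d$ cells. By \eqref{mismatch} and the Cauchy--Schwarz inequality, the right-hand side is therefore at most $CJ_f(c,w)^{1/2}\|v\|_{H^1}$. Choosing $v=u_c-Gf$ and using \ref{A2} proves the bound for $\|Gf-u_c\|_{H^1}$.

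Finally, on $K$ we have
\[
w-\Pi_hu_c=(w-Y_{z_K})+(Y_{z_K}-\Pi_hU_{z_K})-\Pi_h\sum_{z\in\overline K}\varphi_ze_{z,K}.
\]
By \eqref{functional}, \eqref{small}, and \eqref{mismatch}, the norm of this function on $K$ is at most $CH^2\sum_{z\in\overline K}r_z$. We sum the squares over $K$ and add $\|\Pi_h(u_c-Gf)\|\le\|u_c-Gf\|$ to complete the proof.
\end{proof}

The second estimate shows that $J_f$ can be made small. It is the only place where randomness is needed.

\begin{lemma}\label{lem:competitor}
Under the assumptions of Theorem~\ref{thm:main} there is a random variable $\Xi\ge1$ with $\E\Xi\le C$ such that, almost surely, for every $H$ and all measurements that satisfy \eqref{noise},
\[
\min J_f^{1/2}\le C\,\Xi\,H^{s-d-3}\|f\|_{s+d},\qquad\forall f\in H^{s+d}_\per .
\]
\end{lemma}
\begin{proof}
Fix $H$ and $z\in\mathcal N$. The patch $\omega_z$ has side $6H\le1$. The space $W_{\omega_z}$ of Lemma~\ref{lem:local} is deterministic. It is the common kernel of linearly independent bounded functionals $\lambda_1,\dots,\lambda_{n_z}$ on $H^s_\per$, with $n_z\le n$. The sequences
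\[
b_i:=\big(\mu_l^{-(s+d)}\lambda_i(e_l)\big)_l
\]
are square summable. They are linearly independent, because the $e_l$ span a dense subspace. After a change of basis among the $\lambda_i$, we may assume that they are orthonormal.

It follows that the $n_z\times q$ matrix $\Gamma$ with entries
\[
\Gamma_{im}:=\lambda_i(f_m)=\sum_lb_{i,l}\,\xi_{m,l}
\]
has independent standard normal entries. Moreover, Bessel's inequality gives $|\lambda(f)|\le\|f\|_{s+d}$ for the vector $\lambda(f):=(\lambda_i(f))_i$.

Almost surely $\Gamma$ has full row rank. Let $\gamma_z$ be the Frobenius norm of its pseudoinverse $\Gamma^\dagger$. Each diagonal entry of $(\Gamma\Gamma^\intercal)^{-1}$ is the reciprocal of a chi-squared variable with $q-n_z+1$ degrees of freedom, compare \cite{HMT}. Since $q\ge2n+1$, we get
\[
\E\gamma_z^2=\frac{n_z}{q-n_z-1}\le1 .
\]

Now choose $c_z:=\Gamma^\dagger\lambda(f)$ and $w:=\Pi_hGf$. Then $f-F_z\in W_{\omega_z}$, and
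\[
|c_z|\le\gamma_z\|f\|_{s+d},\qquad\|f-F_z\|_s\le S(1+\gamma_z)\|f\|_{s+d}.
\]
Lemma~\ref{lem:local}, applied to $f-F_z$, yields
\[
\|f-F_z\|_{\omega_z}+\|Gf-U_z\|_{\omega_z}\le CH^{s-1}S(1+\gamma_z)\|f\|_{s+d}.
\]
The patch is a union of cells of $\mathcal T_h$, so \eqref{noise} gives
\[
\|Y_z-w\|_{\omega_z}\le\|Gf-U_z\|_{\omega_z}+H^{s-1}|c_z| .
\]
Hence $r_z\le CH^{s-3}S(1+\gamma_z)\|f\|_{s+d}$, and
\[
\min J_f^{1/2}\le CH^{s-3}S\,Z_H\|f\|_{s+d},\qquad Z_H^2:=\sum_{z\in\mathcal N}(1+\gamma_z)^2 .
\]
The claimed inequality follows with $\Xi:=1+S\sup_HH^dZ_H$. Since $\E Z_H^2\le4\card\mathcal N\le CH^{-d}$, we have
\[
\E\sup_HH^{2d}Z_H^2\le C\sum_{j\ge3}2^{-jd}\le C .
\]
The Cauchy--Schwarz inequality and $\E S^2\le C$ now give $\E\Xi\le C$. Only countably many null sets have been excluded, and none depends on $f$ or on the measurements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
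A function $v\in V$ extends to an element of $H^1_\per$, so
\[
|(f-Pf,v)|=|(f,v-Pv)|\le H^\theta\|f\|\,\|v\|_{H^1}.
\]
This gives $\|G(f-Pf)\|_{H^1}\le CH^\theta\|f\|$. In addition, $\|Gf-\Pi_hGf\|\le Ch\|f\|$ and $h\le H^\theta$. Lemma~\ref{lem:reliable}, applied to $Pf$, thus shows that
\begin{equation}\label{certificate}
\|Gf-\widehat G_Hf\|+\|Gf-G_Hf\|_{H^1}\le C\big(H^\theta\|f\|+\min J_{Pf}^{1/2}\big).
\end{equation}
Since $\|Pf\|_{s+d}\le H^{-\theta(s+d)}\|f\|$, Lemma~\ref{lem:competitor} and the definition of $\theta$ give
\begin{equation}\label{minJ}
\min J_{Pf}^{1/2}\le C\,\Xi\,H^{s-d-3-\theta(s+d)}\|f\|=C\,\Xi\,H^\theta\|f\| .
\end{equation}
The theorem follows from \eqref{certificate} and \eqref{minJ}.
\end{proof}

\begin{remark}
The bound \eqref{certificate} holds for every realization of the $f_m$ in $H^s_\per$. The map $f\mapsto\min J_{Pf}$ is a quadratic form of finite rank that is computed from the data. Its largest eigenvalue therefore certifies the error in operator norm, and an unlucky draw can be detected.
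\end{remark}

\begin{remark}
We have $\theta\to1$ as $s\to\infty$, and $H$ exceeds $h$ only by a logarithmic factor. Every rate $h^{1-\delta}$ with $\delta>0$ is thus attained with a bounded number of solutions, at the price of more precise measurements in \eqref{noise}. Piecewise constant functions cannot give a rate better than $h$.
\end{remark}

The reliability estimate applies to every coefficient that is consistent with the data. This gives a stability result.

\begin{corollary}\label{cor:stab}
Under the assumptions of Theorem~\ref{thm:main}, the following holds almost surely. Every coefficient $A'$ that satisfies \ref{A1}--\ref{A2}, with solution operator $G'$, obeys
\[
\|G-G'\|_{L_2\to L_2}\le C\,\Xi\,\eta^{\theta/(s-1)},\qquad\eta:=\Big(\sum_{m=1}^q\|Gf_m-G'f_m\|^2\Big)^{1/2}.
\]
In particular, if $G'f_m=Gf_m$ for $m=1,\dots,q$, then $G'=G$.
\end{corollary}
\begin{proof}
For $\eta>8^{1-s}$ the bound follows from the boundedness of $G$ and $G'$. Otherwise, let $H=2^{-j}\le1/8$ satisfy $\eta\le H^{s-1}$, and set $y_m:=\Pi_hGf_m$. These measurements satisfy \eqref{noise} for both coefficients. So \eqref{certificate} holds for both, with the same $\widehat G_H$ and the same $J_{Pf}$. The estimate \eqref{minJ} for $A$ then gives $\|G-G'\|_{L_2\to L_2}\le C\,\Xi\,H^\theta$. If $\eta>0$, the smallest admissible $H$ is at most $2\eta^{1/(s-1)}$. If $\eta=0$, we let $H\to0$.
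\end{proof}

\subsection{Time-dependent problem}
For \eqref{weakpar} we obtain the same conclusion with a smaller exponent.

\begin{theorem}\label{thm:par}
Assume \ref{A1}--\ref{A3}, and let the data and the method be as in Section~\ref{sec:parmethod}. There is a random variable $\Xi\ge1$ with $\E\Xi\le C$ such that, almost surely, for every $H=2^{-j}$ with $j\ge3$ and all measurements that satisfy \eqref{noise},
\[
\|Gf-\widehat G_Hf\|\le C\,\Xi\,H^{\theta/3}\|f\|,\qquad\forall f\in L_2((0,1)\times\Omega).
\]
\end{theorem}
\begin{proof}
We first check Lemma~\ref{lem:reliable}. The inclusion $(K^H)^H\subset\omega_z$ holds for every vertex $z$ of a coarse cell $K$. Hence \eqref{small} and Lemma~\ref{lem:pardecay} give \eqref{mismatch} as before. The residual of $u_c$ in \eqref{weakpar} consists of the right-hand side of \eqref{residual}, integrated in time, and the additional term
\[
\sum_K\sum_{z\in\overline K}\iint_K\dot\varphi_z\,e_{z,K}\cdot v\,\mathrm{d}x\,\mathrm{d}t .
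\]
Here we have used that $\sum_z\dot\varphi_z=0$. Since $|\dot\varphi_z|\le H^{-2}$, the first bound in \eqref{mismatch} shows that this term is at most $CJ_f^{1/2}\|v\|$. As $u_c(0)=0$, the stability of \eqref{weakpar} gives $\|Gf-u_c\|_{L_2(V)}\le CJ_f^{1/2}$. The estimate of $w-\Pi_hu_c$ is unchanged, so
\[
\|\Pi_hGf-w\|\le CJ_f(c,w)^{1/2}.
\]

In the proof of Lemma~\ref{lem:competitor} we use Lemma~\ref{lem:parlocal} and $\card\mathcal N\le CH^{-d'}$. This gives that lemma with $d'$ in place of $d$, and hence \eqref{minJ}. By \eqref{parpoinc} we also have $\|Gf-\Pi_hGf\|\le Ch\|f\|$.

It remains to estimate $G(f-Pf)$. For $g\in L_2$, the function $G^*g$ solves the backward adjoint problem, so it is bounded by $C\|g\|$ in $L_2(V)\cap H^1(V')$. This space embeds in $H^{1/2}(0,1;L_2)$, see \cite{LM}. Since $H^{1/2}(0,1)$ embeds in the periodic space of order $1/3$, it follows that $\|G^*g\|_{1/3}\le C\|g\|$. Therefore
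\[
|(G(f-Pf),g)|=|(f,(I-P)G^*g)|\le CH^{\theta/3}\|f\|\,\|g\| .
\]
Combining these estimates completes the proof.
\end{proof}

\section{Examples}\label{sec:ex}
The first example concerns anisotropic diffusion. Let $\nu=1$ and $a(v,w)=(\kappa\nabla v,\nabla w)$, where $\kappa$ is symmetric, bounded, and uniformly positive definite. Almost surely, no other coefficient $\kappa'$ of this kind with the same $\alpha$ and $\beta$ reproduces the $q$ observed solutions.

Indeed, Corollary~\ref{cor:stab} gives $G=G'$. The range of $G$ is dense in $V$, so the two bilinear forms agree. Evaluate their difference at $v=w=\zeta\cos(\tau\xi\cdot x)$ and at $v=w=\zeta\sin(\tau\xi\cdot x)$, where $\zeta\in C_0^\infty(\Omega)$. Adding the results, dividing by $\tau^2$, and letting $\tau\to\infty$ gives
\[
\int_\Omega\zeta^2(\kappa-\kappa')\xi\cdot\xi\,\mathrm{d}x=0
\]
for all $\zeta$ and all $\xi\in\R^d$. Hence $\kappa=\kappa'$ almost everywhere.

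The second example is a backward Euler step of length $\tau$ for the thermoelastic system of \cite{MP17}, with Dirichlet conditions on the whole boundary. The unknowns are the displacement $u$ and the temperature $\vartheta$, so $\nu=d+1$. With the effective stress $\sigma$, the strain $\varepsilon$, the expansion coefficient $b$, and the conductivity $\kappa$, the bilinear form is
\[
(\sigma(u):\varepsilon(v_1))-(b\vartheta,\nabla\cdot v_1)+(b\nabla\cdot u,v_2)+(\vartheta,v_2)+\tau(\kappa\nabla\vartheta,\nabla v_2).
\]
It is not symmetric. The coupling terms cancel for $(v_1,v_2)=(u,\vartheta)$, and Korn's inequality then gives \ref{A2}, with a constant that depends on $\tau$. Theorem~\ref{thm:main} therefore applies, however rapidly the material varies.

The last example shows that fewer than $d$ solutions do not suffice, no matter how they are chosen. Let $\nu=1$, $\alpha=1$, $\beta=2$, and $a(v,w)=(Dv,Dw)$. Given $q<d$ solutions $u_m$, choose a measurable unit vector field $\mathbf n$ that is orthogonal to every $\nabla u_m$. The form
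\[
a'(v,w):=a(v,w)+(\mathbf n\cdot\nabla v,\mathbf n\cdot\nabla w)
\]
satisfies \ref{A1}--\ref{A2} and has the same $q$ solutions, but it differs from $a$. Hence its solution operator is not $G$.

The smallest sample size that determines $G$ thus lies between $d$ and the constant in \eqref{param}. We do not know whether it has to depend on the ratio $\Lambda$.

\begin{thebibliography}{99}

\bibitem{BL} I.~Babu\v{s}ka and R.~Lipton. Optimal local approximation spaces for generalized finite element methods with application to multiscale problems. \emph{Multiscale Model. Simul.}, 9:373--406, 2011.

\bibitem{BM} I.~Babu\v{s}ka and J.~M. Melenk. The partition of unity method. \emph{Internat. J. Numer. Methods Engrg.}, 40:727--758, 1997.

\bibitem{BU} G.~Bal and G.~Uhlmann. Reconstruction of coefficients in scalar second-order elliptic equations from knowledge of their solutions. \emph{Comm. Pure Appl. Math.}, 66:1629--1652, 2013.

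\bibitem{BH} M.~Bebendorf and W.~Hackbusch. Existence of $\mathcal H$-matrix approximants to the inverse FE-matrix of elliptic operators with $L^\infty$-coefficients. \emph{Numer. Math.}, 95:1--28, 2003.

\bibitem{BHOT} N.~Boull\'e, D.~Halikias, S.~E. Otto, and A.~Townsend. Operator learning without the adjoint. \emph{J. Mach. Learn. Res.}, 25, 2024.

\bibitem{BHT} N.~Boull\'e, D.~Halikias, and A.~Townsend. Elliptic PDE learning is provably data-efficient. \emph{Proc. Natl. Acad. Sci. USA}, 120, 2023.

\bibitem{BKST} N.~Boull\'e, S.~Kim, T.~Shi, and A.~Townsend. Learning Green's functions associated with time-dependent partial differential equations. \emph{J. Mach. Learn. Res.}, 23, 2022.

\bibitem{BT} N.~Boull\'e and A.~Townsend. Learning elliptic partial differential equations with randomized linear algebra. \emph{Found. Comput. Math.}, 23:709--739, 2023.

\bibitem{BS} A.~Buhr and K.~Smetana. Randomized local model order reduction. \emph{SIAM J. Sci. Comput.}, 40, 2018.

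\bibitem{CMP} A.~Caiazzo, R.~Maier, and D.~Peterseim. Reconstruction of quasi-local numerical effective models from low-resolution measurements. \emph{J. Sci. Comput.}, 85, 2020.

\bibitem{CLLW} K.~Chen, Q.~Li, J.~Lu, and S.~J. Wright. Randomized sampling for basis functions construction in generalized finite element methods. arXiv:1801.06938, 2018.

\bibitem{CM} T.~H. Colding and W.~P. Minicozzi II. Harmonic functions on manifolds. \emph{Ann. of Math.}, 146:725--747, 1997.

\bibitem{HMT} N.~Halko, P.-G. Martinsson, and J.~A. Tropp. Finding structure with randomness: probabilistic algorithms for constructing approximate matrix decompositions. \emph{SIAM Rev.}, 53:217--288, 2011.

\bibitem{HMP} M.~Hauck, C.~Ma, and D.~Peterseim. Local approximation of $A$-harmonic functions and the super-localization conjecture. arXiv:2610.25230, 2026.

\bibitem{Horn} A.~Horn. On the singular values of a product of completely continuous operators. \emph{Proc. Natl. Acad. Sci. USA}, 36:374--375, 1950.

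\bibitem{Li} P.~Li. Harmonic sections of polynomial growth. \emph{Math. Res. Lett.}, 4:35--44, 1997.

\bibitem{LLY} L.~Lin, J.~Lu, and L.~Ying. Fast construction of hierarchical matrix representation from matrix-vector multiplication. \emph{J. Comput. Phys.}, 230:4071--4087, 2011.

\bibitem{LM} J.-L. Lions and E.~Magenes. \emph{Non-Homogeneous Boundary Value Problems and Applications}, Vol.~I. Springer, 1972.

\bibitem{Ma} C.~Ma. A unified framework for multiscale spectral generalized FEMs and low-rank approximations to multiscale PDEs. arXiv:2311.08761, 2023.

\bibitem{MP17} A.~M{\aa}lqvist and A.~Persson. A generalized finite element method for linear thermoelasticity. arXiv:1604.00262, 2016.

\bibitem{MP14} A.~M{\aa}lqvist and D.~Peterseim. Localization of elliptic multiscale problems. \emph{Math. Comp.}, 83:2583--2603, 2014.

\bibitem{OZ} H.~Owhadi and L.~Zhang. Metric-based upscaling. \emph{Comm. Pure Appl. Math.}, 60:675--723, 2007.

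\bibitem{SO} F.~Sch\"afer and H.~Owhadi. Sparse recovery of elliptic solvers from matrix-vector products. \emph{SIAM J. Sci. Comput.}, 46, 2024.

\end{thebibliography}
\end{document}
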